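\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\bb}{\mathfrak b}
\newcommand{\cc}{\mathfrak c}
\newcommand{\m}{\mathfrak m}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\ssl}{\mathfrak{sl}}
\newcommand{\spn}{\mathfrak{sp}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\T}{\mathcal T}
\newcommand{\J}{\mathcal J}
\newcommand{\K}{\mathcal K}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
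\newcommand{\N}{\mathcal N}
\newcommand{\Aa}{\mathcal A}
\newcommand{\OO}{\mathcal O}
\newcommand{\Qq}{\mathcal Q}
\newcommand{\Hh}{\mathcal H}
\newcommand{\wt}{\widetilde}
\newcommand{\git}{/\!\!/}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Quantized symplectic singularities as generalized $W$-algebras]
{Quantized symplectic singularities\\ as generalized $W$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To every conical symplectic singularity $X$ we attach a reductive group $G$, whose Weyl group is the Namikawa Weyl group of $X$, and an affine Hamiltonian $G$-variety $M$ with symplectic singularities, such that $M\git G\to\g\git G$ is the universal Poisson deformation of $X$. The universal quantization of $X$ is the algebra of $G$-invariants in a quantization of $M$. By the same method, the Moore--Tachikawa varieties of any connected reductive group are of finite type and have symplectic singularities.
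\end{abstract}

\maketitle

\section*{Introduction}

Losev and Tsymbaliuk~\cite{LT} identified the universal infinitesimal Cherednik algebras $H_m(\gl_n)$ and $H_m(\spn_{2n})$ with finite $W$-algebras of $\ssl_{n+m}$ and $\spn_{2n+2m}$. The larger Lie algebra does not appear in the defining relations. The theorem of Brieskorn and Slodowy~\cite{Br,Sl} is an older instance of the same phenomenon: a Kleinian singularity is a slice in a nilpotent cone, and its versal deformation comes from the adjoint quotient. We prove that such a hidden reductive group exists for \emph{every} conical symplectic singularity.

Part of this picture is known. Namikawa~\cite{N3,N4} showed that a conical symplectic singularity $X$ has a universal Poisson deformation $\X\to\h/W$, where $W$ is a Weyl group, and Losev~\cite{L3} quantized it. For most Slodowy slices $S\subset\g$ this family is $S\to\g\git G$, by~\cite{LNS}. In that case $S$ is the quotient of the symplectic variety $G\times S$ by $G$, and the $W$-algebra is the algebra of invariants in a quantization of $G\times S$, see~\cite{L1}. For general $X$ we construct the group $G$ and a replacement $M$ for $G\times S$. Thus
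$$\X=M\git G,\qquad X=\mu^{-1}(\N)\git G,$$
where $\mu$ is the moment map and $\N$ is the nilpotent cone. Every filtered quantization of $X$ is a central reduction of $\D^G$, for a single algebra $\D$ that receives a homomorphism from $U(\g)$. This applies, for example, to spherical symplectic reflection algebras. Since every symplectic singularity is formally conical~\cite{XZ}, it also describes all symplectic singularities locally.

The main point is that $M$ is of finite type. The argument settles the same question for the schemes that Ginzburg and Kazhdan constructed in response to the conjecture of Moore and Tachikawa~\cite{MT}. In type $A$ these are Coulomb branches~\cite{BFN}. To our knowledge, their finite generation was open in general; see~\cite{BFN,Bi,CM}.

Several ideas are borrowed. We use the description of regular Higgs bundles by Donagi and Gaitsgory~\cite{DG}, and Kaledin's symplectic form on a torus bundle over a twistor deformation~\cite{Ka}. Building $G$-bundles from exceptional divisors is familiar for surfaces~\cite{FM}. Recovering a Hamiltonian variety from its regular part is the method of Ginzburg and Kazhdan. When $X$ is a Coulomb branch with a given flavor group, the ring objects of~\cite{BFN} lead to spaces of the same kind as $M$. Our comparison with a torus bundle is close to Bellamy's argument in~\cite{Bel}, and the minimal model program was applied to affine closures of symplectic varieties in~\cite{FL}.

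\medskip
The contents of the sections are as follows.

\medskip
$\bullet$ In Section 1, we collect the facts about Poisson deformations and regular centralizers that we need, and we define the group $G$.

\medskip
$\bullet$ In Section 2, we state the main results and deduce them from two claims.

\medskip
$\bullet$ In Section 3, we prove the first claim, a finite generation theorem for torsors under the regular centralizer.

\medskip
$\bullet$ In Section 4, we prove the second claim by constructing such a torsor from $X$.

\medskip
$\bullet$ In Section 5, we treat $W$-algebras, projective functors and Moore--Tachikawa varieties.

\medskip
$\bullet$ The Appendix contains a connectedness lemma.

\section{Basic definitions}

\subsection{Symplectic singularities}
We work over $\CC$. Consider a normal variety with a symplectic form $\omega$ on its smooth locus. It has \emph{symplectic singularities} if $\omega$ extends regularly to a resolution. By~\cite[Theorem 6]{N1}, this holds if and only if the variety has rational Gorenstein singularities. As the canonical class is trivial, this is the same as having canonical singularities.

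Such a variety $X$ is \emph{conical} if it is affine, $\CC[X]$ is nonnegatively graded with $\CC[X]_0=\CC$, and $\omega$ has weight $d>0$. We assume that $X$ is not a point, and we allow ourselves to multiply all degrees by a positive integer.

Our conventions are $\iota_{v_f}\omega=-df$ and $\{f,f'\}=v_f(f')$. Groups act on varieties on the right. A \emph{moment map} is an equivariant map $\mu$ to $\g^*$ such that $\xi\in\g$ acts on functions by $\{\mu^*\xi,\cdot\}$.

\subsection{Universal Poisson deformations}
Let $X$ be a conical symplectic singularity. Fix a $\QQ$-factorial terminalization $Y\to X$, with exceptional prime divisors $D_i$, and put $\h:=H^2(Y^{\reg},\CC)$. For a family over $\h$ or $\h/W$, the superscript $\circ$ denotes the locus where the family is smooth. The following results are due to Namikawa~\cite{N2,N3,N4}; see also~\cite[Section 2]{L3} and~\cite[Sections 4 and 5]{LMM}.

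\begin{thm}\label{namikawa}
(a) The group $\Cl(Y)$ is finitely generated, and $c_1$ identifies $\Cl(Y)\otimes\CC$ with $\h$. The classes $\alpha_i:=-[D_i]$ are linearly independent. They are the simple roots of a root system whose Weyl group $W$ acts on $\h$ as a reflection group.

(b) The variety $X$ has a universal graded Poisson deformation $\X\to\cc:=\h/W$, where $\CC^*$ acts on $\h$ with weight $d$. The total space is an affine cone, and all fibers are varieties with symplectic singularities.

(c) The variety $Y$ has a universal graded Poisson deformation $\Y\to\h$, with a projective morphism $\Y\to\wt\X:=\X\times_\cc\h$. On each fiber this is a crepant birational morphism from a terminal variety, and on the general fiber it is an isomorphism. The singular locus of each fiber of $\Y$ has codimension at least $4$, and $H^1(\Y^\circ,\OO)=0$.

(d) Restriction is an isomorphism $\Pic(\Y^\circ)\to\Cl(Y)$; we write $L_\lambda$ for the line bundle of class $\lambda$. The second cohomology of each fiber $\Y^\circ_t$ is identified with $\h$, and the period map is the identity. That is, if $\lambda_j\in\Cl(Y)$ form a basis of $\h$ with dual coordinates $t_j$, then the relative symplectic form $\omega$ and $\sum_jt_jc_1(L_{\lambda_j})$ have the same class in $H^2_{dR}(\Y^\circ/\h)$.\footnote{The normalization of $c_1$ is absorbed by rescaling the base. The period is often computed over the formal neighborhood of $0\in\h$, which suffices here. Indeed, we use the equality only to find a homogeneous section of a vector bundle on $\Y^\circ$, in Lemma~\ref{form}. By the codimension bound in (c), homogeneous formal sections are algebraic~\cite[Exp.~IX]{SGA2}.}
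\end{thm}

Put $U:=\wt\X^\circ=\X^\circ\times_\cc\h$. Its fiber over $0$ is $X^{\reg}$, which $W$ fixes pointwise. By (c), $U$ is also an open subset of $\Y^\circ$, with complement of codimension at least $2$. Hence $\Pic(U)=\Cl(Y)$.

For a linear subspace $\h'\subset\h$, the preimage of $\h'$ in $U$ is smooth and connected. It is the complement of a subset of codimension at least $2$ in a normal affine cone, so its invertible functions are constant.

\subsection{The group of a symplectic singularity}
Let $Q\subset\Cl(Y)$ be the lattice spanned by the $\alpha_i$. It is the kernel of the restriction $\Pic(U)\to\Pic(X^{\reg})$. Fix a torsion-free subgroup $\Lambda\subset\Cl(Y)$ of finite index that contains $Q$. To obtain one, add to $Q$ lifts of a maximal linearly independent subset of $\Cl(Y)/Q$. When $\Cl(Y)$ is torsion-free, we may take $\Lambda=\Cl(Y)$.

\begin{lem}\label{lattice}
The lattice $\Lambda\subset\h$ is $W$-stable, and $w^*L_\lambda\cong L_{w^{-1}\lambda}$ on $U$ for all $\lambda\in\Lambda$. The simple reflections have the form $s_i(\lambda)=\lambda-\langle\lambda,\alpha_i^\vee\rangle\alpha_i$ with $\alpha_i^\vee\in\mathrm{Hom}(\Lambda,\ZZ)$.
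\end{lem}

\begin{proof}
The group $W$ preserves the relative symplectic form on $U$. Comparing periods on general fibers, we see that $w^*$ acts on $\Pic(U)\otimes\CC=\h$ as $w^{-1}$. Since $W$ acts trivially on $X^{\reg}$, we have $w^*\lambda-\lambda\in Q$ for every $\lambda\in\Pic(U)$. This proves the first two statements. Finally, $s_i(\lambda)-\lambda$ lies in $Q\cap\CC\alpha_i=\ZZ\alpha_i$.
\end{proof}

\begin{defn}
The \emph{group of $X$} (relative to $\Lambda$) is the connected reductive group $G$ with character lattice $\Lambda$, simple roots $\alpha_i$ and simple coroots $\alpha_i^\vee$. For its maximal torus $T$, we let $\T:=\Spec\bigoplus_{\lambda\in\Lambda}L_\lambda$ be the corresponding $T$-torsor over $U$.
\end{defn}

The Weyl group of $G$ is $W$, and $\g^*\git G=\cc$. The Lie algebra $\g$ does not depend on $\Lambda$.

\subsection{Regular centralizers}\label{centralizers}
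In this subsection $G$ is any connected reductive group, with a maximal torus and a Borel subgroup $T\subset B$. We use a nondegenerate invariant form $(\ ,\ )$ to identify $\g^*$ with $\g$ and $\h=(\Lie T)^*$ with $\Lie T$.

The adjoint quotient $\g\to\cc=\h/W$ is flat, its smooth locus is $\g^{\reg}$, and its fibers are varieties with symplectic singularities~\cite{Ko1,He}. Let $\kappa:\cc\to\g^{\reg}$ be a Kostant section. The \emph{regular centralizer} is the smooth affine commutative group scheme
$$J:=\{(s,a)\in\cc\times G\mid \Ad(a)\kappa(s)=\kappa(s)\}\longrightarrow\cc.$$
For $t\in\h$ over $s$, choose $u\in G$ such that $\Ad(u^{-1})\kappa(s)$ lies in $\bb$ and has $\h$-component $t$. Then $u^{-1}J_su\subset B$, and projecting to $T$ defines a homomorphism $\varepsilon:J\times_\cc\h\to T\times\h$.

\begin{thm}[\cite{DG}, {\cite[Section 2.4]{Ng}}]\label{DG}
The homomorphism $\varepsilon$ is an isomorphism over $\h^{\reg}$. For every $\cc$-scheme $V$, it identifies $J(V)$ with the group of $W$-equivariant morphisms $f:V\times_\cc\h\to T$ such that $\alpha(f(v))=1$ whenever $\alpha$ is a root and $v$ is a geometric point over the wall $\alpha^\perp$.
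\end{thm}

By Solomon's theorem~\cite{So}, if $V\to\cc$ is smooth, then the $W$-invariant forms on $V\times_\cc\h$ are exactly the pullbacks of forms on $V$. In particular, $\Lie J=(\Omega^1_\h)^W=\Omega^1_\cc$, and the differential of $\varepsilon$ is the pullback of $1$-forms along $\h\to\cc$.

Let $\K:=\cc\times G$ and $\theta_\K:=(\kappa(s),dg\,g^{-1})$. The form $d\theta_\K$ is symplectic, with moment map $\mu(s,g)=\Ad(g^{-1})\kappa(s)$. Left multiplication makes $\mu:\K\to\g^{\reg}$ a $J$-torsor. If a section $a$ of $J$ corresponds to $f$ under Theorem~\ref{DG}, then
\begin{equation}\label{cocycle}
a^*\theta_\K-\theta_\K=(\kappa,da\,a^{-1})=(t,df\,f^{-1}).
\end{equation}
The first equality holds because $a$ fixes $\kappa$. The second can be checked locally over $\h^{\reg}$, where $\kappa=\Ad(u)t$ and $a=ufu^{-1}$, and the two terms containing $du$ cancel.

Suppose that $\CC^*$ acts on $\h$ with even weight $d$. Then there is a cocharacter $\gamma$ of $G$ with $\kappa(z\cdot s)=z^d\Ad(\gamma(z))\kappa(s)$. The action $z\cdot(s,g)=(z\cdot s,\gamma(z)g)$ gives weight $d$ to $\theta_\K$ and $\mu$. Conjugation by $\gamma$ gives a compatible action on $J$, for which $\varepsilon$ is equivariant.

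\begin{defn}
Let $V\to\cc$ be smooth. A \emph{Liouville structure} on a $J$-torsor $\J\to V$ assigns a $1$-form $\beta_\sigma$ to each \'etale local section $\sigma$, compatibly with restriction. We require that $\beta_{\sigma a}=\beta_\sigma+(\kappa,da\,a^{-1})$, and that $d\beta_\sigma$ be nondegenerate on the fibers of $V\to\cc$.
\end{defn}

The restriction of $d\beta_\sigma$ to the fibers does not depend on $\sigma$, by~\eqref{cocycle}. It therefore makes $V$ a Poisson variety.

\begin{lem}\label{induced}
Let $\J\to V$ be a $J$-torsor with a Liouville structure. Put $P:=(\J\times_\cc\K)/J$, where $[\sigma a,k]=[\sigma,ak]$. Then $P$ is a principal $G$-bundle over $V$ and a $J$-torsor over $V\times_\cc\g^{\reg}$. It has a symplectic form for which $\mu:P\to\g^{\reg}$ is a moment map and $P\to V$ is a Poisson map.
\end{lem}

\begin{proof}
The first statement is clear. A section $\sigma$ identifies $P$ locally with $V\times_\cc\K$. By~\eqref{cocycle}, the forms $\beta_\sigma+\theta_\K$ glue to a $G$-invariant form $\theta$, whose value on $\xi\in\g$ is $(\mu,\xi)$.

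Let $v$ lie in the kernel of $d\theta$. Pairing with $\g$ gives $d\mu(v)=0$. So the $V$-component of $v$ is vertical over $\cc$, and the $\K$-component lies in $\Lie J$. Pairing with vertical vectors of $V$ shows that the first component vanishes. The second then vanishes because $d\theta_\K$ is nondegenerate. Thus $d\theta$ is symplectic.

Let $f$ be a function on $V$, with fiberwise Hamiltonian field $v_f$. At each point, the covector $\iota_{v_f}d\beta_\sigma+df$ comes from $\cc$. The covectors coming from $\cc$ are exactly the contractions of $d\theta_\K$ with $\Lie J$. So the Hamiltonian field of $f$ on $P$ is $v_f$ plus a field in $\Lie J$, and $P\to V$ is Poisson.
\end{proof}

\subsection{Quantizations}
We use two known results. The first is due to Bezrukavnikov and Kaledin~\cite[Theorem 1.8 and Section 6]{BK}; see~\cite[Section 2]{L2} for the graded version.

\begin{thm}\label{BK}
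Let $Z$ be a smooth symplectic variety with $H^1(Z,\OO)=H^2(Z,\OO)=0$. Let $G\times\CC^*$ act on $Z$, where $G$ is reductive and preserves the form, and the form has weight $d>0$. Then $Z$ has a $G\times\CC^*$-equivariant quantization over $\CC[[\hbar]]$, with $\hbar$ of weight $d$.
\end{thm}

\begin{thm}[\cite{L3}, {\cite[Theorem 1.1]{ACET}}]\label{ACET}
A conical symplectic singularity $X$ has a universal filtered quantization, and every filtered quantization of $\CC[X]$ is a specialization of it. A family of filtered quantizations is universal if and only if its associated graded family is the universal Poisson deformation.
\end{thm}

\section{Main Theorem}

Let $X$ be a conical symplectic singularity with group $G$, and let $\N\subset\g$ be the nilpotent cone.

\begin{thm}\label{main1}
There is an affine $\QQ$-factorial variety $M$ with symplectic singularities, with an action of $G\times\CC^*$ and a moment map $\mu:M\to\g$, such that the symplectic form and $\mu$ have weight $d$ and the following hold.

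(a) There is a graded Poisson isomorphism $M\git G\cong\X$ over $\g\git G=\cc$. In particular,
$$X\cong\mu^{-1}(\N)\git G.$$

(b) The preimage $M^\circ$ of $\X^\circ$ is a principal $G$-bundle over $\X^\circ$, and $\mu(M^\circ)\subset\g^{\reg}$. The complement of $M^\circ$ has codimension at least $2$.

(c) The $T$-torsor associated with the principal $B$-bundle $M^\circ\cap\mu^{-1}(\bb)\to U$ is $\T$.

Moreover, let $M'$ be a normal affine $G$-variety with an equivariant map to $\g$ and an isomorphism $M'\git G\cong\X$ over $\cc$, satisfying (b) and (c). Then $M'\cong M$ as $G$-varieties over $\X\times_\cc\g$.
\end{thm}

By (c), the $B$-semi-invariant functions of weight $\lambda$ on $M^\circ\cap\mu^{-1}(\bb)$ are the sections of $L_\lambda$. For $\lambda$ ample, the semi-invariants of weights $k\lambda$, $k\geq0$, therefore recover $\Y$, just as one obtains the Grothendieck--Springer resolution from $T^*G$.

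\begin{thm}\label{main2}
There is a $\ZZ$-filtered algebra $\D$, with a rational action of $G$ and a quantum comoment map $\Phi:U(\g)\to\D$, such that $\gr\D=\CC[M]$ and $\gr\Phi=\mu^*$. As an algebra over the center $Z(\g)$ of $U(\g)$, the algebra $\D^G$ is the universal filtered quantization of $X$. Hence every filtered quantization of $\CC[X]$ has the form
$$\bigl(\D/\D\,\Phi(\m)\bigr)^G$$
for a maximal ideal $\m\subset Z(\g)$.
\end{thm}

The proofs rest on two claims, which are established in Sections 3 and 4 respectively. In the first, $G$ is an arbitrary connected reductive group.

\begin{claim}\label{closure}
Let $\B\to\cc$ be a flat morphism of affine varieties. Assume that its fibers are varieties with rational Gorenstein singularities, and that $\omega_{\B/\cc}$ is trivial. Let $\B'\subset\B$ be a nonempty open subset that is smooth over $\cc$, and let $P\to\B'$ be a $J$-torsor. Then $\CC[P]$ is finitely generated. The variety $\Spec\CC[P]$ has trivial canonical class and canonical singularities, and it contains $P$ as an open subset with complement of codimension at least $2$.
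\end{claim}

\begin{claim}\label{torsor}
Up to isomorphism, there is a unique $J$-torsor $\J\to\X^\circ$ whose associated $T$-torsor over $U$ is $\T$. It is $\CC^*$-equivariant, and it has a Liouville structure of weight $d$ that induces the Poisson structure of $\X^\circ$.
\end{claim}

\begin{proof}[Proof of Theorem~\ref{main1}]
Apply Lemma~\ref{induced} to the torsor of Claim~\ref{torsor}. We obtain a symplectic $G\times\CC^*$-variety $M^\circ$, which is a $J$-torsor over $\X^\circ\times_\cc\g^{\reg}$.

The family $\B:=\X\times_\cc\g$ satisfies the hypotheses of Claim~\ref{closure}. Indeed, its fibers are products of varieties with symplectic singularities, and the top power of the relative symplectic form trivializes $\omega_{\B/\cc}$. Hence $M:=\Spec\CC[M^\circ]$ is a variety with canonical singularities, and $M\setminus M^\circ$ has codimension at least $2$. The symplectic form extends to a nondegenerate form on $M^{\reg}$, so $M$ has symplectic singularities. The action and the moment map extend to $M$.

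We have $\CC[M]^G=\CC[\X^\circ]=\CC[\X]$, which gives (a). The open set $\X^\circ$ is covered by principal open subsets of $\X$, and $M^\circ\to\X^\circ$ is an affine morphism. So $M^\circ$ is the whole preimage of $\X^\circ$, which gives (b). Part (c) follows from the definition of $\varepsilon$.

To see that $M$ is $\QQ$-factorial, we use the exact sequence of the $G$-bundle $M^\circ\to\X^\circ$ from~\cite[Proposition 6.10]{Sa}:
$$0\to\CC[M^\circ]^\times/\CC^*\to\Lambda^W\to\Pic(\X^\circ)\to\Pic(M^\circ)\to\Pic(G).$$
Here $\Lambda^W$ is the character group of $G$. The map $\Pic(\X^\circ)\to\Pic(U)^W$ has finite kernel, as this kernel embeds in $H^1(W,\CC^*)$. By (c), the composite $\Lambda^W\to\Pic(U)^W$ is the inclusion, which has finite index. Since $\Pic(G)$ is finite, we conclude that
\begin{equation}\label{units}
\CC[M^\circ]^\times=\CC^*\quad\text{and}\quad\Cl(M)=\Pic(M^\circ)\ \text{is finite}.
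\end{equation}

Finally, let $M'$ be as in the last statement. The preimage of $\kappa(\cc)$ in $M'^\circ$ is a $J$-torsor over $\X^\circ$, and $M'^\circ$ is induced from it as in Lemma~\ref{induced}. By (c) and Claim~\ref{torsor}, this torsor is isomorphic to $\J$. So $M'^\circ\cong M^\circ$, and $M'\cong M$ by normality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Let $Z$ be the smooth locus of a $\QQ$-factorial terminalization of $M$. The action of the connected group $G\times\CC^*$ lifts to the terminalization. The terminalization is Cohen--Macaulay, has no higher cohomology of $\OO$, and is smooth in codimension $3$ by~\cite{N5}. Therefore
$$H^0(Z,\OO)=\CC[M],\qquad H^1(Z,\OO)=H^2(Z,\OO)=0.$$
By~\eqref{units} and the Kummer sequence, $H^1(M^\circ,\ZZ/p)=0$ for all large primes $p$. As $M^\circ$ is open in $Z$, we get $H^1(Z,\CC)=0$.

Let $\Qq$ be the equivariant quantization of $Z$ given by Theorem~\ref{BK}. Every Poisson vector field on $Z$ is Hamiltonian, and every function lifts to $\Gamma(Z,\Qq)$. Arguing order by order in $\hbar$, we find that each $\xi\in\g$ acts on $\Qq$ as $\hbar^{-1}\ad\Phi(\xi)$, where $\Phi(\xi)$ is a lift of $\mu^*\xi$. This lift is unique up to $\hbar\CC[[\hbar]]$. Since $G\times\CC^*$ is reductive, we can choose $\Phi$ linear, $G$-equivariant and of weight $d$. Then
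$$[\Phi(\xi),\Phi(\eta)]=\hbar\,\xi\cdot\Phi(\eta)=\hbar\,\Phi([\xi,\eta]).$$

Let $\D_\hbar\subset\Gamma(Z,\Qq)$ be the subalgebra of $G\times\CC^*$-finite vectors. It is a graded torsion-free $\CC[\hbar]$-algebra with $\D_\hbar/\hbar\D_\hbar=\CC[M]$. So $\D:=\D_\hbar/(\hbar-1)$ is filtered, with $\gr\D=\CC[M]$. Each $G$-isotypic component of $\CC[M]$ is a finite $\CC[\X]$-module, so its degrees are bounded below. Hence the filtration is separated, and on $\D^G$ it starts in degree $0$.

The algebra $\D^G$ commutes with $\Phi(\g)$, so $\Phi(Z(\g))$ is central in it. The associated graded of $Z(\g)\to\D^G$ is $\CC[\cc]\to\CC[\X]$. In particular, $\D^G$ is free over $Z(\g)$, and it is universal by Theorem~\ref{ACET}. The last statement follows because taking $G$-invariants is exact.
\end{proof}

\section{Affine closures of $J$-torsors}

In this section we prove Claim~\ref{closure}. The variety $P$ is smooth and quasi-affine. It is irreducible, because its general fiber over $\B'$ is a torus. We show that $P$ has a volume form with no poles at infinity relative to $\B$, and then we apply the minimal model program.

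\subsection{The volume form}
Let $\nu$ be a generator of $\omega_{\B/\cc}$, and let $\Omega_\cc$ and $\Omega_\h$ be constant volume forms. Let $\eta$ be a generator of the line bundle $\det(\Lie J)^*$ on the affine space $\cc$. We regard $\eta$ as an invariant relative top form on $P$. Then
$$\Omega:=\nu\wedge\Omega_\cc\wedge\eta$$
is a nowhere vanishing volume form on $P$.

Put $\wt\B:=\B\times_\cc\h$. It is flat over $\h$, and its fibers are varieties with rational Gorenstein singularities. So $\wt\B$ is a variety with rational Gorenstein singularities~\cite{El}. Its canonical sheaf is generated by $\wt\Omega:=\nu\wedge\Omega_\h$. Hence $\wt\Omega$ is regular on every resolution of $\wt\B$.

Over $\h^{\reg}$, the variety $\wt P:=P\times_\cc\h$ is a $T$-torsor. A rational section identifies it birationally with $\wt\B\times T$. Let $\eta_T$ be an invariant volume form on $T$.

\begin{lem}\label{cancel}
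Up to a nonzero constant, the pullback of $\Omega$ to $\wt P$ is $\wt\Omega\wedge\eta_T$.
\end{lem}

\begin{proof}
Let $\delta$ be the Jacobian of $\h\to\cc$, so that $\Omega_\cc=\delta\,\Omega_\h$. By Section~\ref{centralizers}, the determinant of $d\varepsilon$ is also $\delta$. Hence $\eta=\delta^{-1}\eta_T$ up to a constant, and the two factors cancel.
\end{proof}

By a \emph{model} of $P$ we mean a normal affine variety $A$ over $\B$ with $A\times_\B\B'=P$. Models exist. Indeed, cover $\B'$ by finitely many principal open subsets $\B_f$. Each $\CC[P]_f$ is the ring of functions on the affine variety $P|_{\B_f}$. So there is a finitely generated $\CC[\B]$-subalgebra of $\CC[P]$ with the same localizations, and the spectrum of its normalization is a model.

\begin{lem}\label{nopoles}
Let $A$ be a model of $P$, and let $\widehat A\to A$ be a resolution that is an isomorphism over $P$. Then $\Omega$ is regular on $\widehat A$.
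\end{lem}

\begin{proof}
Suppose that $\Omega$ has a pole along a prime divisor $E\subset\widehat A$. Then $E$ does not meet $P$, so it maps into $\B\setminus\B'$. Extend $\ord_E$ to a normalized divisorial valuation $v$ of $\CC(\wt P)$, with ramification index $e$. By the Hurwitz formula,
$$\ord_v(\Omega)+1=e\,(\ord_E(\Omega)+1)\leq0.$$

The valuation $v$ is nonnegative on $\CC[\B]$, and hence on its integral extension $\CC[\wt\B]$. Let $\widehat\B\to\wt\B$ be a resolution, and let $\overline T$ be a smooth projective toric compactification of $T$. Since $\widehat\B\times\overline T$ is proper over $\wt\B$, the valuation $v$ has a center on it.

By Lemma~\ref{cancel}, the form $\Omega$ on $\widehat\B\times\overline T$ has at most simple poles, and only along the simple normal crossing divisor $\partial:=\widehat\B\times(\overline T\setminus T)$. Therefore $\ord_v(\Omega)+1$ is at least the log discrepancy of $v$ with respect to $\partial$. This log discrepancy is positive unless the center of $v$ is a stratum of $\partial$. Every stratum dominates $\widehat\B$. Thus $E$ dominates $\B$, a contradiction.
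\end{proof}

\subsection{Finite generation}
We use the following case of~\cite[Theorem 1.2]{BCHM}. If $\widehat A\to A$ is a projective birational morphism to an affine variety and $(\widehat A,\Delta)$ is klt, then $\bigoplus_{k\geq0}H^0(\widehat A,\lfloor k(K_{\widehat A}+\Delta)\rfloor)$ is a finitely generated $\CC[A]$-algebra.

\begin{proof}[Proof of Claim~\ref{closure}]
Choose a model $A$. Choose a projective resolution $\widehat A\to A$ that is an isomorphism over $P$, such that $D:=\widehat A\setminus P$ is a simple normal crossing divisor. By Lemma~\ref{nopoles}, the canonical divisor $\dv\Omega$ is effective, and it is supported on $D$. The pair $(\widehat A,\frac12D)$ is klt, and
$$F:=2\left(\dv\Omega+\tfrac12D\right)$$
is an effective divisor with support exactly $D$. The algebra $\bigoplus_{k\geq0}H^0(\widehat A,kF)$ is finitely generated, and so is its homomorphic image
$$\bigcup_{k\geq0}H^0(\widehat A,kF)=\CC[P].$$

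The variety $\overline P:=\Spec\CC[P]$ is normal and is itself a model of $P$. The complement of $P$ in $\overline P$ contains no prime divisor, since otherwise some function on $P$ would have a pole along it. So $\Omega$ generates the canonical sheaf of $\overline P$. By Lemma~\ref{nopoles} applied to $\overline P$, the singularities of $\overline P$ are canonical.
\end{proof}

\section{The $J$-torsor of a symplectic singularity}

In this section we prove Claim~\ref{torsor}, so $G$ is again the group of $X$. We lift the action of $W$ to $\T$ and take equivariant sections. The exceptional divisors provide the required normalization on the central fiber.

\subsection{The Weyl group action}
The bundles $L_{\alpha_i}$ are trivial on $X^{\reg}$, and we fix trivializations of them. They reduce $\T|_{X^{\reg}}$ to a torsor $\T_0$ under the center $Z(G)=\bigcap_i\ker\alpha_i$.

Choose $\CC^*$-linearizations of the $L_\lambda$, for $\lambda$ in a basis of $\Lambda$. The fixed trivializations are semi-invariant, because $\CC[X^{\reg}]^\times=\CC^*$. After multiplying the degrees by an integer and twisting by a cocharacter of $T$, we may assume that they are invariant and that $d$ is even. Thus $\CC^*$ acts on $\T$ and preserves $\T_0$.

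\begin{lem}\label{Waction}
The action of $W$ on $U$ has a unique lift to $\T$ that satisfies $w(p\cdot\tau)=w(p)\cdot w(\tau)$ for $\tau\in T$ and fixes $\T_0$ pointwise. This lift commutes with $\CC^*$.
\end{lem}

\begin{proof}
By Lemma~\ref{lattice}, each $w$ has a lift satisfying the first condition. Since $\CC[U]^\times=\CC^*$, the lift is unique up to an element of $T$.

The group $W$ acts trivially on $Z(G)$. So $p\cdot\tau\mapsto p\cdot w(\tau)$, for $p\in\T_0$, is a well-defined lift over $X^{\reg}$. It differs from the restriction of any global lift by a morphism $X^{\reg}\to T$, which is constant. Hence exactly one global lift fixes $\T_0$. By uniqueness, these lifts form an action, and it commutes with $\CC^*$.
\end{proof}

For a root $\alpha$, let $U_\alpha\subset U$ be the preimage of the wall $\alpha^\perp$.

\begin{lem}\label{walls}
(a) There is a unique open and closed subscheme $E_\alpha\subset\T^{s_\alpha}$ that contains $\T_0$ and is a torsor over $U_\alpha$ under $\ker\alpha$. It is $\CC^*$-stable, and $wE_\alpha=E_{w\alpha}$.

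(b) Let $u\in U$ have stabilizer $W'\subset W$. Then the fiber $\T_u$ contains a $W'$-fixed point that lies in $E_\alpha$ for every $\alpha$ with $s_\alpha\in W'$.
\end{lem}

\begin{proof}
Let $W'$ be the stabilizer of a point of $\h$, and let $U'\subset U$ be the preimage of $\h^{W'}$. A local section of $\T$ over $U'$ describes the action of $W'$ by a family of cocycles $W'\to T$. Since $H^1(W',T)$ is finite, the coboundaries form an open subgroup of the algebraic group of cocycles. The class of the cocycle is therefore locally constant on $U'$. It is trivial on $X^{\reg}$, and $U'$ is connected. Thus $\T^{W'}\to U'$ is a torsor under $T^{W'}$.

(a) The subgroup $\ker\alpha$ has index at most $2$ in $T^{s_\alpha}$. So $\T^{s_\alpha}/\ker\alpha\to U_\alpha$ is a $\CC^*$-equivariant \'etale cover of degree at most $2$. The image of $\T_0$ is a section of it over $X^{\reg}$. By Lemma~\ref{connected} of the Appendix, this section extends uniquely to $U_\alpha$. Let $E_\alpha$ be its preimage in $\T^{s_\alpha}$. The remaining assertions follow from uniqueness.

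(b) The intersection of $\T^{W'}$ with all the $E_\alpha$, for $s_\alpha\in W'$, is open and closed in $\T^{W'}$, and it contains $\T_0$. Every connected component of the torsor $\T^{W'}$ maps onto $U'$.
\end{proof}

\subsection{The torsor and its Liouville structure}
For an $\X^\circ$-scheme $V$, let $\J(V)$ be the set of $W$-equivariant $U$-morphisms $\sigma:V\times_\cc\h\to\T$ that send every geometric point over a wall $\alpha^\perp$ into $E_\alpha$.

\begin{lem}\label{Jtorsor}
The functor $\J$ is a $\CC^*$-equivariant $J$-torsor over $\X^\circ$, and its associated $T$-torsor is $\T$.
\end{lem}

\begin{proof}
The Weil restriction of $\T$ along the finite flat map $U\to\X^\circ$ is smooth over $\X^\circ$, and so is its $W$-fixed locus. The functor $\J$ is open in this fixed locus, because $E_\alpha$ is open in $\T^{s_\alpha}$ and $U\to\X^\circ$ is a closed map. By Theorem~\ref{DG}, $J(V)$ acts simply transitively on $\J(V)$ whenever the latter is nonempty. It remains to see that $\J\to\X^\circ$ is surjective.

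The fiber of $U$ over a point of $\X^\circ$ is $W\times^{W'}F$, where $F$ is a local Artinian scheme supported at a point $u$ with stabilizer $W'$. Choose $p\in\T_u$ as in Lemma~\ref{walls}(b). The sections of $\T$ over $F$ through $p$ form a torsor under a vector group, so one of them is $W'$-equivariant. Its $W$-translates define a point of $\J$.

Evaluation is a map $\J\times_\cc\h\to\T$ compatible with $\varepsilon$, which identifies the associated $T$-torsor. The whole construction is $\CC^*$-equivariant.
\end{proof}

\begin{lem}\label{form}
There is a $T$-invariant and $W$-invariant $1$-form $\theta_\T$ on $\T$, of weight $d$, with the following properties. Its value on $\xi\in\Lie T$ is $(t,\xi)$, where $t$ is the projection to $\h$. On the fibers of $t$, the form $d\theta_\T$ is the pullback of $\omega$.
\end{lem}

\begin{proof}
We first work over $\Y^\circ$, where $\T$ is also defined. Since $H^1(\Y^\circ,\OO)=0$, the map
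$$\mathbb H^2(\Y^\circ,\Omega^{\geq1}_{\Y^\circ/\h})\to H^2_{dR}(\Y^\circ/\h)$$
is injective. So the equality of Theorem~\ref{namikawa}(d) holds already in the first group.

Take a basis $\lambda_j$ of $\Lambda$ and local generators $e_{j,a}$ of the $L_{\lambda_j}$, regarded as functions on $\T$. The equality says that there are local relative $1$-forms $\theta_a$ with $d\theta_a=\omega$ such that the relative forms
$$\theta_a+\sum_jt_j\,d\log e_{j,a}$$
glue. The obstruction to lifting the resulting relative form to a $T$-invariant absolute form lies in $H^1(\Y^\circ,\OO)\otimes\h^*=0$.

Restrict such a lift to $U$. The two required properties are homogeneous of weight $d$, and they are preserved by $W$. So we may take the component of weight $d$ and average over $W$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{torsor}]
Let $\sigma$ be a section of $\J$ over an \'etale $V\to\X^\circ$. The form $\sigma^*\theta_\T$ on $V\times_\cc\h$ is $W$-invariant, so it descends to a form $\beta_\sigma$ on $V$. If $a\in J(V)$ corresponds to $f$, then $\beta_{\sigma a}-\beta_\sigma=(t,df\,f^{-1})$. On the fibers, $d\beta_\sigma$ is $\omega$. By~\eqref{cocycle}, this is the required Liouville structure.

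For uniqueness, it suffices to show that a $J$-torsor $\J'$ is trivial if its associated $T$-torsor $\T'$ is trivial. The group $W$ acts on $\T'$. Over $U_\alpha$, the image of $\J'$ generates a subtorsor $E'_\alpha\subset(\T')^{s_\alpha}$ under $\ker\alpha$. By Theorem~\ref{DG}, $\J'$ is the sheaf of equivariant sections of $\T'$ with values in $E'_\alpha$ over each wall.

Write $\T'=U\times T$. Invertible functions on $U$ and on $U_\alpha$ are constant. So $W$ acts by $w(u,\tau)=(wu,c_w\,w(\tau))$ with $c_w\in T$, and $E'_\alpha$ is given by $\alpha(\tau)=b_\alpha$ with $b_\alpha\in\CC^*$. After a translation in $T$, we may assume that $b_{\alpha_i}=1$ for all simple roots. Then $s_i$ fixes $(u,1)$ for $u\in U_{\alpha_i}$, so $c_{s_i}=1$. Thus the unit section is $W$-equivariant, and over each wall it lies in the corresponding $E'_{w\alpha_i}=wE'_{\alpha_i}$. It is a global section of $\J'$.
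\end{proof}

\section{Consequences}

\subsection{$W$-algebras and infinitesimal Cherednik algebras}
Let $S$ be the Slodowy slice at a nilpotent element $e$ of a simple Lie algebra $\g$, and let $X=S\cap\N$. By~\cite{LNS}, the map $S\to\cc$ is the universal Poisson deformation of $X$, with the following exceptions: $e$ is regular; $e$ is subregular and $\g$ is not simply laced; $e$ has two Jordan blocks in type $C$; or $e$ lies in the $8$-dimensional orbit in type $G_2$.

Suppose that $e$ is not one of these. Take for $Y$ the Springer resolution of $X$, and for $\Lambda$ the lattice of homogeneous line bundles. Then $G$ is the simply connected group with Lie algebra $\g$. The variety $G\times S$ satisfies (b) and (c) of Theorem~\ref{main1}, so $M\cong G\times S$. By~\cite[Theorem 1.2]{ACET}, the algebra $\D^G$ is the finite $W$-algebra $U(\g,e)$.

The algebras $H_m(\gl_n)$, $m\geq2$, and $H_m(\spn_{2n})$, $m\geq1$, are of this kind by~\cite{LT}. So the Lie algebras $\ssl_{n+m}$ and $\spn_{2n+2m}$ are intrinsic to them: they are the Lie algebras of the groups of the corresponding symplectic singularities.

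In general, $G$ does not act freely on $M$.

\begin{ex}
Let $X\subset\so_n$, $n\geq5$, be the closure of the orbit of Jordan type $(3,1,\ldots,1)$. Then $Y$ is the cotangent bundle of a quadric, the exceptional divisor is twice a generator of $\Pic(Y)$, and $G=\mathrm{SL}_2$. The variety $\X$ consists of the elements of rank at most $2$ in $\so_n$. The uniqueness statement of Theorem~\ref{main1} gives $M=\CC^2\otimes\CC^n$.
\end{ex}

\subsection{Projective functors}
Let $\Aa:=\D^G$ be the universal quantization of $X$. For a finite dimensional $G$-module $V$, the space $\Hh_V:=(V\otimes\D)^G$ is an $\Aa$-bimodule. Let $\m_\lambda\subset Z(\g)$ be the maximal ideal that corresponds to $\lambda\in\h$ under the Harish-Chandra isomorphism.

\begin{cor}
The bimodule $\Hh_V$ is Harish-Chandra: $\gr\Hh_V$ is a finite $\CC[\X]$-module, of generic rank $\dim V$. The quotient $\Hh_V/\m_\lambda\Hh_V$ is a direct sum of bimodules with generalized right central characters $\lambda+\nu$, where $\nu$ runs over the weights of $V$.
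\end{cor}

\begin{proof}
We have $\gr\Hh_V=(V\otimes\CC[M])^G$. This is a finite module because $M$ is of finite type, and its rank is given by Theorem~\ref{main1}(b).

On $G$-invariant vectors, right multiplication by $\Phi(\xi)$ agrees with the action of $\xi$ on the tensor product $V\otimes\D$ of left $\g$-modules. Hence the right action of $Z(\g)$ on the quotient is the restriction of its action on $V\otimes(\D/\Phi(\m_\lambda)\D)$. The claim now follows from Kostant's theorem on tensor products~\cite{Ko2}.
\end{proof}

Thus every quantized conical symplectic singularity has analogues of the projective functors on $\g$-modules.

\subsection{Moore--Tachikawa varieties}
Let $G$ be any connected reductive group, and let $b\geq1$. Let $J_b\subset J\times_\cc\cdots\times_\cc J$ be the kernel of the product of the $b$ factors. The Ginzburg--Kazhdan scheme attached to a sphere with $b$ boundary circles is
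$$\mathcal W_b:=\Spec\,\CC[\K\times_\cc\cdots\times_\cc\K]^{J_b}.$$
These schemes satisfy the gluing rules predicted in~\cite{MT}; see~\cite{BFN,CM}. The conjecture of~\cite{MT} asks for symplectic varieties, and the next theorem shows that this is what they are.

\begin{thm}\label{MT}
For every connected reductive $G$ and every $b\geq1$, the scheme $\mathcal W_b$ is an affine variety of finite type with symplectic singularities, and the action of $G^b$ on it is Hamiltonian.
\end{thm}

\begin{proof}
The quotient $P:=(\K\times_\cc\cdots\times_\cc\K)/J_b$ is a $J$-torsor over $\g^{\reg}\times_\cc\cdots\times_\cc\g^{\reg}$, namely the contracted product of $b$ copies of $\K\to\g^{\reg}$. We have $\mathcal W_b=\Spec\CC[P]$. Claim~\ref{closure}, applied to $\B=\g\times_\cc\cdots\times_\cc\g$, shows that $\mathcal W_b$ is of finite type and has canonical singularities. It also shows that $\mathcal W_b\setminus P$ has codimension at least $2$.

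By~\eqref{cocycle}, the forms $\sigma^*\theta_\K$ define a Liouville structure on $\K\to\g^{\reg}$. On the fibers, their differential is the Kirillov--Kostant form. The sum of $b-1$ such structures is a Liouville structure on the contracted product of the first $b-1$ torsors. By Lemma~\ref{induced}, $P$ is symplectic. The form is the differential of the sum of the $b$ forms $\theta_\K$, so the action of each factor $G$ is Hamiltonian. As in the proof of Theorem~\ref{main1}, $\mathcal W_b$ has symplectic singularities.
\end{proof}

\begin{cor}
Let $\mu_1,\ldots,\mu_b$ be the moment maps of $\mathcal W_b$, and let $S_1,\ldots,S_b\subset\g$ be Slodowy slices. Then every connected component of $\bigcap_i\mu_i^{-1}(S_i)$ is an affine variety with symplectic singularities.
\end{cor}

\begin{proof}
Denote the intersection by $Z$. The action map $G^b\times Z\to\mathcal W_b$ is a base change of the product of the smooth maps $G\times S_i\to\g$. So $Z$ is normal with rational Gorenstein singularities, and $Z^{\reg}=Z\cap\mathcal W_b^{\reg}$. Slodowy slices are Poisson transversals~\cite{GG}, so $Z^{\reg}$ is a symplectic submanifold.
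\end{proof}

These intersections are the proposed Higgs branches of the genus zero theories of class $\mathcal S$ with arbitrary regular punctures.

\appendix

\section{A connectedness lemma}

We keep the notation of Section 4.

\begin{lem}\label{connected}
Let $U''\to U_\alpha$ be a $\CC^*$-equivariant finite \'etale cover of degree at most $2$. Then every section over $X^{\reg}$ extends uniquely to $U_\alpha$.
\end{lem}

\begin{proof}
Since $U_\alpha$ and $X^{\reg}$ are connected, it suffices to exclude the case where $U''$ is connected of degree $2$ and splits over $X^{\reg}$. Put $2n=\dim X$ and $k=\dim\alpha^\perp$.

Let $C$ be the normalization of the cone $\wt\X\times_\h\alpha^\perp$ in $U''$. The ring $\CC[C]$ is a graded normal domain, finite over a nonnegatively graded algebra with degree zero part $\CC$. So $C$ is again a cone, of dimension $2n+k$. Its complete local ring at the vertex is a domain.

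The preimage $C_0\subset C$ of $X$ is cut out by $k$ equations. By Grothendieck's connectedness theorem~\cite[Exp.~XIII, Th\'eor\`eme 2.1]{SGA2}, the completion of $C_0$ at the vertex cannot be disconnected by removing a closed subset of dimension less than $2n-1$. The preimage of the singular locus of $X$ has dimension at most $2n-2$. Its complement in $C_0$ consists of two disjoint copies of $X^{\reg}$, and each has the vertex in its closure. This is a contradiction.
\end{proof}

\end{document}
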